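\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\lcp}{\operatorname{lcp}}
\newcommand{\ans}{\operatorname{ans}}
\newcommand{\occ}{\mathit{occ}}
\newcommand{\gap}[2]{{\ast}\{#1,#2\}}

\title{String Indexing for Patterns with\\ Logarithmically Many Edits, Gaps or Wildcards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study how to index a text of length $n$ for patterns of length $m$ with up to $k$ edits, mismatches or wildcards. Errata trees and their successors have query time exponential in $k$, so they are slower than scanning the text once $k$ is a large enough multiple of $\log n$. We show that this exponential cost can be moved into the space. With $\occ$ denoting the output size, our results are as follows.
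\begin{itemize}
\item For $1\le r\le k$, an index for $k$ edits with query time $O(m+2^r(k^{O(1)}\log n+\occ))$ and space $(2^kn)^{O((k/r)\log(2k/r))}$. For every constant $\eps>0$, this handles $O(\log n)$ edits with polynomial preprocessing and query time $O(m+n^\eps+\occ^{1+\eps})$. Under the Strong Exponential Time Hypothesis this is impossible for $\omega(\log n)$ edits.
\item For $1\le r\le\min(k,\log n)$, an index for $k$ wildcards with query time $O(m+2^rk\log n+\occ)$ and space $n^{O(k/r)}$. For $k\ge\sqrt{\log n}$ it yields the optimal query time $O(m+\occ)$ in space $2^{O(k\sqrt{\log n})}$.
\item A pointer machine lower bound that matches the exponents of both wildcard indexes over a wide range of parameters.
\end{itemize}
The first index also supports mismatches and variable length gaps. All indexes are exact, and they work for any pattern length and any polynomial-size alphabet.
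\end{abstract}

\section{Introduction}
A string index stores a text $t$ of length $n$ so that the occurrences of a query pattern $p$ of length $m$ can be listed quickly. For exact occurrences the suffix tree~\cite{Weiner} needs $O(n)$ space and $O(m+\occ)$ query time, where $\occ$ is the size of the output.

We are concerned with three standard relaxations of exact matching. A \emph{$k$-edit index} lists the pairs $(i,j)$ such that $t[i,j]$ is within edit distance $k$ of $p$. A \emph{$k$-mismatch index} does the same for Hamming distance. A \emph{$k$-bounded wildcard index} accepts patterns in which up to $k$ of the $m$ symbols are wildcards, each matching any one character. Such queries arise whenever the data is noisy or the pattern is only partly known, as in the search for biological sequences and motifs.

The main difficulty is the dependence on $k$. Bille, G{\o}rtz, Vildh{\o}j and Vind~\cite{BGVV} asked whether a sublinear query time forces the size or the query time to be exponential in the number of wildcards or gaps. Navarro conjectured such a barrier for mismatches and edits (see~\cite{CFS}). Conditional and pointer machine lower bounds now say that an exponential cost has to be paid somewhere~\cite{AN,CFS,Williams}. They do not say that it has to be paid at query time. Yet the known indexes with query time subexponential in $k$ need far more than exponential space, such as $2^{\Omega(k^2)}$ or $n^{\Omega(k)}$. For $k=c\log n$ edits, with $c$ a large constant, we know of no earlier index of polynomial size with truly sublinear query time. We prove the following.
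\begin{itemize}
\item The exponential factor in the query time of a $k$-edit index can be lowered to $2^{\gamma k}$, for any constant $\gamma>0$, using space polynomial in $2^kn$. So $O(\log n)$ edits can be handled in polynomial space with search time $n^\eps$.
\item For wildcards, search time $n^\eps k$ is possible in space $2^{O(k/\eps)}$ for all $k\ge\eps\log n$. This is one point on a trade-off that is optimal on pointer machines, up to constant factors in the exponent.
\item For $k\ge\sqrt{\log n}$ wildcards, the space for query time $O(m+\occ)$ drops from exponential in $k^2$ to exponential in $k\sqrt{\log n}$. This is again optimal on pointer machines, unless $k$ is very large.
\end{itemize}
The first result carries over to mismatches and to patterns with \emph{variable length gaps}.

\subsection{Previous Work}
The errata trees of Cole, Gottlieb and Lewenstein~\cite{CGL} are the basis of most worst-case results. For edits they use $O(nL)$ space and $O(m+L\log\log n+3^k\occ)$ query time, where $L=(c_0\log n)^k/k!$ for a constant $c_0$. For wildcards the query time is $O(m+2^k\log\log n+\occ)$. Most later work reduces the space. There are linear space indexes for wildcards~\cite{BGVV,LNV} and for errors~\cite{CLSTW,BBM}, and Kociumaka and Radoszewski~\cite{KR} saved a factor $\log n$ for wildcards and mismatches at no cost in time. All these indexes have query time exponential in $k$. Locality-sensitive hashing for edit distance also pays a factor $3^k$, although it only gives approximate answers~\cite{McCauley}.

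Fewer results spend space in order to save time. Tsur~\cite{Tsur} widened the fan-out of errata trees to a parameter $\alpha$. For constant $k$ this gives search time $O(\log\log n)$ in space $n^{1+\eps}$. For growing $k$, his factor $(\log_\alpha n)^k$ stays exponential unless $\alpha=n^{1-o(1)}$, and then the space is $n^{\Omega(k)}$. Bille et~al.~\cite{BGVV} reached query time $O(m+\occ)$ for wildcards using space $O(\sigma^{k^2}n\log^k\log n)$, where $\sigma$ is the alphabet size.

The case $k=c\log n$ has been studied for the dictionary version of wildcard indexing, known as partial match. Andoni, Jiang and Weinstein~\cite{AJW} obtained expected query time $n^{1-1/\Theta(c\log^2c)}$ with space $O(n^{1.1})$. The structures in~\cite{CIP,GGKS} have truly sublinear query time, but their space is exponential in the length of the pattern. Table~\ref{tab} lists the bounds closest to ours.

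\begin{table}[t]\centering\scriptsize
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Type}&\textbf{Query Time}&\textbf{Space}&\textbf{Solution}\\\hline
Edits&$O(m+L\log\log n+3^k\occ)$&$O(nL)$&\cite{CGL}\\
&$O(m+(\log_\alpha n)^k\log\log n+3^k\occ)$&$O(n(\alpha\log\alpha\log n)^k)$&\cite{Tsur}\\
&$O(m+2^r(k^{O(1)}\log n+\occ))$&$(2^kn)^{O((k/r)\log(2k/r))}$&Theorem~\ref{thm:edit}\\\hline
Wildcards&$O(m+\sigma^k\log\log n+\occ)$&$O(n)$&\cite{BGVV}\\
&$O(m+2^k\log\log n+\occ)$&$O(n\log^{k-1}n)$&\cite{CGL,KR}\\
&$O(m+2^rk\log n+\occ)$&$n^{O(k/r)}$&Theorem~\ref{thm:wild}\\
&$O(m+\occ)$&$O(\sigma^{k^2}n\log^k\log n)$&\cite{BGVV}\\
&$O(m+\occ)$&$n2^{O(k\min(k,\sqrt{\log n}))}$&Theorem~\ref{thm:opt}\\\hline
\end{tabular}
\caption{Indexes for $k$ edits or wildcards. Here $L=(c_0\log n)^k/k!$, and $\alpha$ and $r$ are parameters. The last row assumes $k\ge\log\log n$.}\label{tab}
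\end{table}

Two kinds of lower bounds are relevant. The Strong Exponential Time Hypothesis (SETH) implies that for all $C,\delta>0$ there is a $c$ such that no index for $k=c\log n$ has construction time $O(n^C)$ and query time $O(n^{1-\delta})$. For wildcards this follows from a reduction of Williams~\cite{Williams} (see~\cite{GGKS}). For mismatches and edits it is due to Cohen-Addad, Feuilloley and Starikovskaya~\cite{CFS}. On pointer machines, Afshani and Nielsen~\cite{AN} showed that query time $O(m+2^{k/2}+\occ)$ for wildcards needs space $n^{1+\Omega(1/\log k)}$ when $3\sqrt{\log n}\le k=o(\log n/\log\log n)$. They concluded that the exponent $k^2$ of Bille et~al.\ is almost tight at $k=3\sqrt{\log n}$, and they suggested that both the upper and the lower bounds could be improved.

\subsection{Our Results}
Our main result is a time-space trade-off for edit distance.

\begin{theorem}\label{thm:edit}
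Let $t$ be a string of length $n$, and let $1\le r\le k$. There is a $k$-edit index for $t$ with space and construction time $(2^kn)^{O((k/r)\log(2k/r))}$ and query time $O(m+2^r(k^{O(1)}\log n+\occ))$. There is a $k$-mismatch index with the same space and construction time and with query time $O(m+2^rk^{O(1)}\log n+\occ)$.
\end{theorem}

\begin{corollary}\label{cor:log}
For all constants $c,\eps>0$ and all $k\le c\log n$, a $k$-edit index with query time $O(m+n^\eps+\occ^{1+\eps})$ can be built in polynomial time. For mismatches the query time is $O(m+n^\eps+\occ)$.
\end{corollary}

The SETH bound is often summarized as excluding polynomial preprocessing for $k=\Theta(\log n)$. However, its constant $c$ depends on the degree $C$, and Corollary~\ref{cor:log} shows that this dependence is essential. The two results together locate the threshold. Under SETH, polynomial preprocessing allows truly sublinear queries for $k=O(\log n)$ and not for $k=\omega(\log n)$.

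An errata tree splits the search into several branches at each error, and each branch may hold a constant fraction of the candidates. We keep these branches together in one precomputed set. A candidate with $\kappa$ errors left gets weight $8^\kappa$, in the spirit of searching with lies~\cite{RMKWS}. When the pattern departs from what nearly all the weight predicts, one branch keeps the bulk of the candidates and charges each of them an error. Every other branch has very small weight or has used many errors. The departure may occur anywhere in a long string, so we cannot afford to record its position. We record only a short piece of one column of the edit distance table. The use of heavy and light branches comes from Cole et~al.~\cite{CGL}, and the use of a large fan-out from Tsur~\cite{Tsur}.

For wildcards we obtain a sharper bound by a simpler method.

\begin{theorem}\label{thm:wild}
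Let $t$ be a string of length $n$, and let $1\le r\le\min(k,\log n)$ be an integer. There is a $k$-bounded wildcard index for $t$ with space $n^{O(k/r)}$ and query time $O(m+2^rk\log n+\occ)$.
\end{theorem}

With $r$ about $\eps\log n$ the space is $2^{O(k/\eps)}$, however large $k$, $m$ and $\sigma$ are. The index resembles a multi-level range tree with large fan-out~\cite{BM}. It handles $k/r$ wildcards per level and branches only once for all of them.

\begin{theorem}\label{thm:opt}
Let $t$ be a string of length $n$, and let $k\ge\log\log n$. There is a $k$-bounded wildcard index for $t$ with space $n2^{O(k\min(k,\sqrt{\log n}))}$ and query time $O(m+\occ)$.
\end{theorem}

We use the reduction of Bille et~al.~\cite{BGVV}, which treats short patterns separately in the manner of filtering search~\cite{Chazelle86}. For $k\le\sqrt{\log n}$ it is enough to apply it to errata trees. The new range is $k>\sqrt{\log n}$, where we apply it to Theorem~\ref{thm:wild}.

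\begin{theorem}\label{thm:lower}
Let $r$ be an integer with $2\log(k+\log n)\le r\le\min(k/32,(\log n)/8)$. On a pointer machine, a $k$-bounded wildcard index or $k$-mismatch index with query time $O(m+2^r+\occ)$ needs space
\[
n\cdot2^{\Omega(k\min(r,\,(\log n)/r))}
\]
for some text of length $n$ over three letters.
\end{theorem}

For $r\ge\sqrt{\log n}$ the bound is $n^{\Omega(k/r)}$. This matches Theorem~\ref{thm:wild}, applied with parameter $\lfloor r/4\rfloor$. Taking $r=\lfloor\min(k/32,\sqrt{\log n})\rfloor$ shows that the exponent in Theorem~\ref{thm:opt} is optimal for $100\log\log n\le k\le2^{\sqrt{\log n}/3}$. In particular, the search time $n^\eps$ in Corollary~\ref{cor:log} cannot be made polylogarithmic for mismatches on a pointer machine. The proof uses the counting method of Chazelle~\cite{Chazelle90} and Afshani~\cite{Afshani}, which was first applied to wildcards in~\cite{AN}.

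\subsubsection{Variable Length Gaps}
A variable length gap $\gap{a}{b}$ matches any string of length at least $a$ and at most $b$. Consider a pattern $p_0\,\gap{a_1}{b_1}\,p_1\cdots\gap{a_j}{b_j}\,p_j$, and let $A=\sum a_i$ and $B=\sum b_i$. All three indexes of Bille et~al.~\cite{BGVV} for such patterns have a factor $2^{B-A}$ in the query time. We can lower it as far as we wish.

\begin{theorem}\label{thm:gaps}
Let $t$ be a string of length $n$, and let $1\le r\le k$. There is an index for $t$ with space and construction time $(2^kn)^{O((k/r)\log(2k/r))}$ that handles all patterns with $m$ characters and variable length gaps with $B\le k$. It reports the $\occ$ matching substrings in time $O(m+2^r(k^{O(1)}\log n+\occ))$.
\end{theorem}

\section{Preliminaries}
Logarithms are in base 2. Our indexes use a word RAM whose words can hold an address into the index. Characters are integers bounded by a polynomial in $n$. For a string $x$ we write $x[i]$ for its $i$th character, $x_{\le i}$ for its prefix of length $i$, and $x_{>i}$ for the rest. The length of the longest common prefix of $x$ and $u$ is $\lcp(x,u)$. Substrings of $t$ and $p$ are represented by their end points.

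\subsection{Edit Distance}
The edit distance $\ed(x,u)$ is the least number of insertions, deletions and substitutions that turn $x$ into $u$. It is at least the difference of the two lengths. It changes by at most one when a character is appended to either string, and $\ed(ax,au)=\ed(x,u)$ for a character $a$. Splitting an optimal alignment gives
\begin{equation}\label{eq:split}
\ed(xx',u)=\min_{0\le j\le|u|}\bigl(\ed(x,u_{\le j})+\ed(x',u_{>j})\bigr),
\end{equation}
and likewise with the two arguments exchanged.

\subsection{Comparing the Pattern with the Text}
The first tool combines matching statistics~\cite{CL} with nearest common ancestor queries~\cite{HT} in the suffix tree. A wildcard counts as a character that does not occur in $t$.

\begin{lemma}[\cite{CL,HT}]\label{lem:lcp}
There is a structure of size $O(n)$ for $t$ such that, after $O(m)$ time is spent on $p$, the $\lcp$ of any substring of $p$ and any substring of $t$ can be found in constant time.
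\end{lemma}

\begin{lemma}[Landau and Vishkin~\cite{LV}]\label{lem:lv}
Let $y$ be a substring of $t$ and $u$ a substring of $p$. Given the structure of Lemma~\ref{lem:lcp}, any $O(k)$ values of the form $\min(k+1,\ed(y_{\le i},u_{\le j}))$ can be computed in total time $O(k^2)$.
\end{lemma}

\section{An Edit Index with Subexponential Query Time}\label{sec:edit}
This section proves Theorem~\ref{thm:edit}. We describe a search tree with two integer parameters $\beta\ge8$ and $1\le D\le k+1$. We then bound its size and its search cost, and finally choose the parameters.

\subsection{Items and Instances}
An \emph{item} is a pair $(s,\kappa)$, where $s$ is a possibly empty substring of $t$ and $\kappa\in\{0,\ldots,k\}$ is its \emph{budget}. Its \emph{weight} is $8^\kappa$, and it \emph{accepts} a string $u$ if $\ed(s,u)\le\kappa$. Each item also has a label, which is inherited by all items derived from it. Whenever a rule below would produce a negative budget, no item is produced.

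An \emph{instance} $I$ is a multiset of items, and $w(I)$ is its total weight. Let $\ans(I,u)$ be the set of labels of the items of $I$ that accept $u$. The \emph{root instance} $I_0$ contains the item $(t[i,j],k)$ with label $(i,j)$ for all $1\le i\le j\le n$. A query asks for $\ans(I_0,p)$. Everything below also holds if $I_0$ contains only some of these items.

To \emph{read} a character $a$, we replace each item $(s,\kappa)$ as follows. If $s$ starts with $a$, it becomes $(s_{>1},\kappa)$. Otherwise it is replaced by
\begin{itemize}
\item its \emph{blind successors}, which are $(s,\kappa-1)$ and, if $s$ is non-empty, $(s_{>1},\kappa-1)$, and
\item the items $(s_{>d+1},\kappa-d)$ for all $d\ge1$ with $s[d+1]=a$.
\end{itemize}
The blind successors do not depend on $a$. We write $I\pi$ for the instance obtained from $I$ by reading the characters of a string $\pi$ in order.

\begin{lemma}\label{lem:read}
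Let $I$ be an instance and $\pi$ a string.
\begin{enumerate}
\item[(a)] $\ans(I,\pi u)=\ans(I\pi,u)$ for every string $u$.
\item[(b)] If the string of an item of $I$ starts with $\pi$, then the item yields one item of $I\pi$, with the same budget. Otherwise the items it yields have smaller budgets and at most half its weight in total.
\item[(c)] If $I\pi$ is non-empty, then $\pi$ is within edit distance $k$ of a substring of $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to prove (a) for a single character $a$. The case where $s$ starts with $a$ is clear. Otherwise, an optimal alignment of $s$ with $au$ deletes some $d\ge0$ characters of $s$ and then inserts $a$, substitutes $a$ for $s[d+1]$, or matches $a$ with $s[d+1]$. In the first two cases the deletions can be postponed. Hence $\ed(s,au)$ is the minimum of $1+\ed(s,u)$, of $1+\ed(s_{>1},u)$ if $s$ is non-empty, and of $d+\ed(s_{>d+1},u)$ over all $d\ge1$ with $s[d+1]=a$. These terms correspond to the successors of the item.

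For (b), an item that does not start with the character being read is replaced by items with at most $2/8+\sum_{d\ge1}8^{-d}<1/2$ times its weight. No step increases a weight or a budget. For (c), induction on $|\pi|$ shows that an item derived from $(s,\kappa)$ has the form $(s_{>i},\kappa')$ with $\ed(s_{\le i},\pi)\le\kappa-\kappa'$.
\end{proof}

\subsection{The Search Tree}
Every node of the tree corresponds to a non-empty instance, and the root corresponds to $I_0$. Children with empty instances are omitted. Consider a node $I$ of weight $W$.

The \emph{spine} of $I$ is the longest string $y$ such that the items whose strings start with $y$ have weight at least $(1-1/\beta)W$. It is unique, since any two strings with this property are prefixes of a common item. Let $\ell=|y|$, and let $I^+$ consist of the items that start with $y$. The node has two groups of children. The first serves patterns that follow the spine almost to its end, and the second serves those that leave it earlier.

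\paragraph{Exits.}
Each integer $\rho$ with $\max(0,\ell-D)\le\rho\le\ell$ is an \emph{exit}. Let $J=Iy_{\le\rho}$. The exit stores the list of labels of the items of $J$ that accept the empty string, without repetitions.

The \emph{mass} of a character $a$ at this exit is the sum of $8^{\kappa-d}$ over all items $(s,\kappa)$ of $J$ and all $0\le d\le\kappa$ with $s[d+1]=a$. The total mass is at most $\frac87W$. A character is \emph{frequent} if its mass exceeds $W/(2\beta)$. We pack the other characters greedily into \emph{buckets} of mass at most $W/\beta$, so that all buckets but one have mass above $W/(2\beta)$. There are at most $3\beta$ frequent characters and buckets altogether, and a table maps each character to its class. Note that $y[\rho+1]$ is frequent when $\rho<\ell$. The exit has the following children.
\begin{itemize}
\item For each frequent character $a$, other than $y[\rho+1]$ if $\rho<\ell$, the \emph{exact child} $Ja$. The edge to it is labeled $y_{\le\rho}a$.
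\item For each bucket $C$, the \emph{blind child}. It consists of the blind successors of those items of $J$ whose strings do not start with a character of $C$.
\item For each bucket $C$, the \emph{bucket child}. It consists of the items $(s_{>d},\kappa-d)$ for all $(s,\kappa)$ in $J$ and all $0\le d\le\kappa$ with $s[d+1]\in C$.
\end{itemize}

\paragraph{Early departures.}
Suppose that $\ell>D$. A \emph{profile} is a function $\varphi$ from the integers $i$ with $\max(0,\ell-2D)\le i\le\ell$ to $\{1,\ldots,D\}$, such that consecutive values differ by at most one and $\varphi(i)\ge|i-(\ell-D)|$. There are at most $D9^D$ profiles. The node has these further children.
\begin{itemize}
\item The \emph{minority child} $I\setminus I^+$.
\item For each $D\le e\le k$, the \emph{far child} $F_e$. It consists of the items $(s_{>\ell},\kappa-e)$ for $(s,\kappa)$ in $I^+$.
\item For each profile $\varphi$, the \emph{near child} $N_\varphi$. It consists of the items $(s_{>i},\kappa-\varphi(i))$ for $(s,\kappa)$ in $I^+$ and all $i$ with $\varphi(i)<D$.
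\end{itemize}

\begin{lemma}\label{lem:weights}
Bucket and minority children have weight at most $W/\beta$. Blind, far and near children have weight at most $W/2$. Exact children have weight at most $(1-\frac1{2\beta})W$.
\end{lemma}
\begin{proof}
The weight of a bucket child is the mass of its bucket, and the minority child is light by the choice of $y$. Blind and far children have weight at most $W/4$. A near child has weight at most $W\sum_i8^{-\varphi(i)}\le(\frac18+\frac27)W<W/2$.

Consider an exact child with label $\pi=y_{\le\rho}a$. The items of $I$ that start with $\pi$ have weight less than $(1-1/\beta)W$. For $\rho=\ell$ this holds because $y$ is longest, and for $\rho<\ell$ it holds because they lie outside $I^+$. By Lemma~\ref{lem:read}(b), the other items lose at least half their weight.
\end{proof}

Every non-empty instance has weight at least one, so the tree is finite.

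\subsection{Searching the Tree}
To search a node $I$ for a suffix $u$ of $p$, compute $\rho=\lcp(y,u)$. If $\rho\ge\ell-D$, use exit $\rho$ as follows.
\begin{enumerate}
\item If $\rho=|u|$, report the list of the exit.
\item If $u[\rho+1]$ is frequent, search its exact child for $u_{>\rho+1}$.
\item If $u[\rho+1]$ lies in a bucket, search the blind child of that bucket for $u_{>\rho+1}$ and its bucket child for $u_{>\rho}$.
\end{enumerate}
If instead $\rho<\ell-D$, let $f(j)=\ed(y,u_{\le j})$ for $0\le j\le|u|$.
\begin{enumerate}
\item[4.] Search the minority child for $u$. For every $j$ with $D\le f(j)\le k$, search $F_{f(j)}$ for $u_{>j}$. If $|u|\ge\ell-D$, also search $N_\varphi$ for $u_{>\ell-D}$, where
\[
\varphi(i)=\min\bigl(D,\ \ed(y_{\le i},u_{\le\ell-D})\bigr).
\]
\end{enumerate}
This function $\varphi$ is a profile. In particular it is never zero, because $\rho<\ell-D$ means that $u_{\le\ell-D}$ is not a prefix of $y$.

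\begin{lemma}\label{lem:correct}
The union of the reported lists is $\ans(I,u)$.
\end{lemma}
\begin{proof}
We use induction from the leaves. Cases 1 and 2 follow from Lemma~\ref{lem:read}(a).

In case 3, write $u_{>\rho}=av$, with $a$ in the bucket $C$. By Lemma~\ref{lem:read}(a), we must find the labels of the items $(s,\kappa)$ of $J$ that accept $av$. If a derived item accepts the string it is searched for, then $(s,\kappa)$ accepts $av$, because the lost budget pays for the operations performed. Conversely, suppose that $(s,\kappa)$ accepts $av$. If $s$ starts with a character of $C$, the item itself is in the bucket child. Otherwise, by Lemma~\ref{lem:read}(a), either a blind successor accepts $v$, or $(s_{>d+1},\kappa-d)$ accepts $v$ for some $d$ with $s[d+1]=a$. In the latter case $(s_{>d},\kappa-d)$ is in the bucket child and accepts $av$.

In case 4, the minority child accounts for the items outside $I^+$. By~\eqref{eq:split}, the near and far children report no wrong label. Now suppose that $(yz,\kappa)\in I^+$ accepts $u$, and choose $j$ with $\ed(yz,u)=f(j)+\ed(z,u_{>j})$. If $f(j)\ge D$, then $(z,\kappa-f(j))\in F_{f(j)}$ accepts $u_{>j}$.

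If $f(j)<D$, then $j>\ell-D$. Splitting once more, there is an $i\le\ell$ with
\[
f(j)=\ed(y_{\le i},u_{\le\ell-D})+\ed(y_{>i},u[\ell-D+1,j]).
\]
The first term is less than $D$. Hence $i$ is in the domain of $\varphi$, and the term equals $\varphi(i)$. So $N_\varphi$ contains $(y_{>i}z,\kappa-\varphi(i))$, and this item accepts $u_{>\ell-D}$.
\end{proof}

\subsection{The Size of the Tree}
Let $P=6\beta(D+1)+D9^D+2$. Every node has fewer than $P$ children, not counting far children. Let $\Lambda=256\beta P$. Each item in a child is derived from one item in the parent, so we can speak of the descendants of an item.

\begin{lemma}\label{lem:size}
An item with budget $\kappa$ in a node of weight $W$ has at most $4\beta W^2\Lambda^\kappa$ descendants, itself included.
\end{lemma}
\begin{proof}
We first count the items that $(s,\kappa)$ yields in the children without losing budget. There is at most one in the minority child, and none in blind, far or near children. There is one in an exact or bucket child of exit $\rho$ only if $s$ starts with $y_{\le\rho}$ and $s[\rho+1]$ belongs to the class of that child. For $\rho<\ell$ this class does not contain $y[\rho+1]$, so in all cases $\rho=\lcp(s,y)$. Thus the exact and bucket children together contain at most one such item.

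Next let $e\ge1$. In any one child, the items derived from $(s,\kappa)$ have total weight at most $\frac87\cdot8^\kappa$, so at most $2\cdot8^e$ of them have budget $\kappa-e$. Among the far children only $F_e$ can contain such an item. There are therefore at most $2P8^e$ in all.

By induction and Lemma~\ref{lem:weights}, the number of descendants is at most
\[
1+4\beta W^2\Lambda^\kappa\Bigl(1-\frac1{2\beta}+\frac1{\beta^2}+2P\sum_{e\ge1}(8/\Lambda)^e\Bigr).
\]
Each of the last two terms in the parentheses is at most $1/(8\beta)$. So the total is at most $1+(4\beta-1)W^2\Lambda^\kappa\le4\beta W^2\Lambda^\kappa$.
\end{proof}

The root has at most $n^2$ items and weight at most $8^kn^2$. Every node contains an item, and it stores $O(P+k)$ pointers and at most $D+1$ tables and lists of size $n^{O(1)}$. The tree therefore has size
\begin{equation}\label{eq:size}
S=n^{O(1)}(\beta2^D)^{O(k)}.
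\end{equation}
Following the definitions directly builds it in time polynomial in this bound.

\subsection{The Cost of a Search}
Case 2 makes a single recursive call, so the search may follow many exact edges in a row without branching. A \emph{run} is a maximal chain of calls linked by case 2. We bound the number of runs and then show how to execute each one quickly.

Fix $0<\theta\le1/2$ and $\alpha>0$. Let $\kappa(I)$ be the largest budget in $I$, and define
\[
\Gamma(I)=w(I)^\alpha\,2^{\theta\kappa(I)}\ \ge\ 1.
\]

\begin{lemma}\label{lem:runs}
Suppose that $\beta^{-\alpha}\le\theta/8$, and that $D>k$ or $D\ge(2/\theta)\log(256/\theta^3)$. Then a search from $I$ reports at most $\Gamma(I)$ lists and consists of at most $(4/\theta)\Gamma(I)$ runs.
\end{lemma}
\begin{proof}
No child has a larger weight or a larger maximum budget than its parent, so $\Gamma$ does not increase along a run. Suppose that a run ends at $I'$ in case 3 or 4. We bound the values of $\Gamma$ over the calls that it makes, as multiples of $\Gamma(I')$.

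There is at most one call to a blind or near child. All its items have lost budget, so it contributes at most $2^{-\theta}\le1-\theta/2$. There is at most one call to a bucket or minority child, which contributes at most $\beta^{-\alpha}\le\theta/8$.

There are no far children if $D>k$. Otherwise, since $f(j)\ge|j-\ell|$, the child $F_e$ is called at most $2e+1$ times. With $x=2^{-\theta/2}\le1-\theta/4$, the far children contribute at most
\[
\sum_{e\ge D}(2e+1)2^{-\theta e}\le x^D\sum_{e\ge0}(2e+1)x^e=x^D\frac{1+x}{(1-x)^2}\le\frac{\theta^3}{256}\cdot\frac{32}{\theta^2}=\frac\theta8.
\]
The values of $\Gamma$ over all the calls thus sum to at most $(1-\theta/4)\Gamma(I)$. By induction, the number of runs is at most $1+(4/\theta)(1-\theta/4)\Gamma(I)\le(4/\theta)\Gamma(I)$. A run that reports a list reports only one and makes no calls, so the bound on lists follows in the same way.
\end{proof}

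\begin{lemma}\label{lem:jump}
With $O(kS)$ additional space, a run can be executed in time $O(k\log S+k^2)$, apart from reporting.
\end{lemma}
\begin{proof}
The exact edges form a forest, and every run starts at the root $I$ of one of its trees. For a node $v$ of that tree, let $\pi(v)$ be the concatenation of the labels on the path from $I$ to $v$. The search takes an exact edge if and only if its label is a prefix of the remaining pattern. A run for $u$ therefore ends at the deepest node $v$ such that $\pi(v)$ is a prefix of $u$.

The instance of $v$ is $I\pi(v)$. By Lemma~\ref{lem:read}(c), we can store $\pi(v)$ as a sequence of at most $2k+1$ substrings of $t$ and single characters. Lemma~\ref{lem:lcp} then tests in time $O(k)$ whether it is a prefix of $u$.

We store a centroid decomposition of each tree and apply this test to the centroid $v$ of the current component. If the test fails, the target lies outside the subtree of $v$, and we continue in the component containing the parent of $v$. If it succeeds, one $\lcp$ query and one table lookup at $v$ show either that $v$ is the target or which child leads to it. We continue in the component of that child. The target is found after $O(\log S)$ tests. There, Lemma~\ref{lem:lv} provides $\varphi$ and the values $f(j)\le k$ in time $O(k^2)$.
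\end{proof}

\subsection{Obtaining the Index}
Let $W_0=8^kn^2$, and choose
\[
\theta=\frac r{2k},\qquad
\alpha=\frac r{2\log W_0},\qquad
\beta=\bigl\lceil(8/\theta)^{1/\alpha}\bigr\rceil,\qquad
D=\min\Bigl(k+1,\Bigl\lceil\frac2\theta\log\frac{256}{\theta^3}\Bigr\rceil\Bigr).
\]
Since $\alpha<1$, we have $\beta\ge8$. Lemma~\ref{lem:runs} applies, and $\Gamma(I_0)\le2^{r/2}\cdot2^{r/2}=2^r$. Moreover,
\[
\beta^k\le2^kW_0^{\theta^{-1}\log(8/\theta)}
\qquad\text{and}\qquad
2^{Dk}=2^{O(k\theta^{-1}\log(1/\theta))}.
\]
So~\eqref{eq:size} gives $S=(2^kn)^{O((k/r)\log(2k/r))}$, and in particular $\log S=O(k^{O(1)}\log n)$.

A query spends $O(m)$ time on Lemma~\ref{lem:lcp} and performs $O(k2^r)$ runs, each taking time $O(k^{O(1)}\log n)$. It reads at most $2^r$ lists, each of length at most $\occ$. Repeated labels are suppressed by marking them in an array, which is cleared after the query. This proves Theorem~\ref{thm:edit} for edits.

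\subsection{Mismatches}
For mismatches, an item $(s,\kappa)$ accepts $u$ if $|s|=|u|$ and the Hamming distance is at most $\kappa$. We make three changes to the construction.
\begin{itemize}
\item A non-empty item that does not start with the character being read has only the blind successor $(s_{>1},\kappa-1)$. An empty item has no successor. Masses and bucket children use only $d=0$.
\item We set $D=0$ and have no near children. We keep the far children $F_1,\ldots,F_k$.
\item Case 4 searches the minority child for $u$. If $|u|\ge\ell$ and the Hamming distance $e$ between $y$ and $u_{\le\ell}$ is at most $k$, it also searches $F_e$ for $u_{>\ell}$. Here $e\ge1$, since $\rho<\ell$.
\end{itemize}
Correctness is immediate in each of the four cases. The proofs of Lemmas~\ref{lem:read}(b,c), \ref{lem:weights}, \ref{lem:size} and~\ref{lem:jump} still apply. In Lemma~\ref{lem:runs} the single call to $F_e$ takes the place of the near child, and no condition on $D$ is needed.

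Now every item yields at most one item in all the children that are called. The reported lists are therefore disjoint, and reporting takes $O(\occ)$ time in total. This completes the proof of Theorem~\ref{thm:edit}.

For Corollary~\ref{cor:log}, assume $\eps\le1$ and take $r=\min(k,\lfloor\frac12\eps^2\log n\rfloor)$. Then $k/r$ is bounded by a constant, so the space and the construction time are polynomial. Also, $2^r\occ$ is at most $n^\eps$ if $\occ\le n^{\eps/2}$, and at most $\occ^{1+\eps}$ otherwise.

\section{A Tight Trade-Off for Wildcards}\label{sec:wild}
We now prove Theorem~\ref{thm:wild}. It suffices to achieve it with $4^r$ in place of $2^r$, since we can then replace $r$ by $\lceil r/2\rceil$. Let $g=\lceil k/r\rceil$ and $\beta=\lceil n^{1/r}\rceil\ge2$.

\subsection{Phases}
A \emph{state} is a pair $(I,o)$, where $I$ is a set of text positions and $o$ is an offset into the pattern. The search enters this state only if $p_{\le o}$ occurs at every position of $I$. Its task is to report the positions of $I$ at which all of $p$ occurs. We call $t[i+o,n]$ the \emph{string} of $i\in I$, and we keep $I$ sorted by these strings. The initial state is $(\{1,\ldots,n\},0)$.

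The search is organized in \emph{phases}. A phase starts in a state $(I_0,o_0)$ with an empty set $X$ of \emph{deferred} positions, and it fixes the block size $\tau=\lceil|I_0|/(4\beta g)\rceil$. It then performs up to $g$ steps. In each step the sorted set $I$ of the current state $(I,o)$ is divided into blocks of $\tau$ consecutive positions, the last of which may be shorter. With $u=p_{>o}$, the step proceeds as follows.
\begin{enumerate}
\item Let $z$ be the longest prefix of $u$ without wildcards. Find by binary search the interval $R$ of positions in $I$ whose strings start with $z$. If $z=u$ or $R$ is empty, report $R$ and stop.
\item Let $I'$ be the union of the blocks contained in $R$. Add the other blocks that meet $R$ to $X$. If $I'$ is empty, stop.
\item Let $y$ be the longest common prefix of the strings of $I'$. Compare the first $\min(|u|,|y|)$ symbols of $u$ and $y$. If they do not match, stop. If they match and $|u|\le|y|$, report $I'$ and stop.
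\item Let $o'=o+|y|$, and add one to $o'$ if $u[|y|+1]$ is a wildcard. Move to the state with offset $o'$ whose positions are those $i\in I'$ with $i+o'-1\le n$.
\end{enumerate}
When the phase ends, we start a \emph{light} phase in $(X,o_0)$. If it completed $g$ steps without stopping, we also start a \emph{heavy} phase in its final state. Phases on empty sets are skipped.

In each step, a position is either discarded because $p$ does not occur there, reported, deferred, or kept. So every occurrence is reported exactly once.

\begin{lemma}\label{lem:depth}
A chain of nested phases in a search contains at most $r$ heavy and at most $r$ light phases.
\end{lemma}
\begin{proof}
We have $|y|\ge|z|$, so every completed step moves the offset past the wildcard that follows $z$. Hence a heavy phase starts at least $g$ wildcards later than its parent, while a light phase starts at the same offset as its parent. This allows at most $k/g\le r$ heavy phases.

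Each step defers at most two blocks, and none if $\tau=1$. If $\tau>1$, then $\tau\le|I_0|/(2\beta g)$. So $|X|\le|I_0|/\beta$, and $\beta^r\ge n$ allows at most $r$ light phases.
\end{proof}

\subsection{Obtaining the Index}
The \emph{outcome} of a step consists of two numbers and three bits. The numbers $a$ and $a'$ count the blocks that lie wholly before and wholly after $R$. Two bits say whether the first and the last block meeting $R$ are contained in $R$. The third bit is the one tested in item 4, and it is zero if the step stops earlier. The sets $I'$ and $X$, the string $y$ and the next state are determined by the start of the phase and the outcomes so far. We can therefore precompute a phase as a tree with one node for each sequence of outcomes.

\begin{lemma}\label{lem:phase}
The tree of a phase has $\beta^{O(g)}$ nodes.
\end{lemma}
\begin{proof}
A step removes at least $(a+a'-1)\tau$ positions from the current set, and no position returns during the phase. So the numbers $a$ and $a'$ of all its steps sum to at most $|I_0|/\tau+g\le5\beta g$. There are at most $2g$ of them. The number of sequences of outcomes is thus at most $(g+1)\,8^g\binom{5\beta g+2g}{2g}=\beta^{O(g)}$.
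\end{proof}

Each node stores its sorted sets, a table of its children, and pointers to the at most two phases that can follow it. By Lemma~\ref{lem:depth}, we only need to build phases to nesting depth $2r$. The index then has $\beta^{O(gr)}$ nodes, each of size $(n\beta g)^{O(1)}$. Since $r\le\log n$, we have $\beta^r\le n^2$, so the space is $n^{O(g)}=n^{O(k/r)}$.

A search visits fewer than $2^{2r+1}$ phases. By Lemma~\ref{lem:lcp}, each binary search takes $O(\log n)$ time. The comparisons in item 3 take one $\lcp$ query per step and one per wildcard passed, which is $O(k)$ for the whole phase. The query time is therefore $O(m+4^rk\log n+\occ)$, and Theorem~\ref{thm:wild} follows.

\section{Wildcard Indexes with Optimal Query Time}\label{sec:opt}
The next lemma is the reduction of Bille et~al.~\cite{BGVV}, with the patterns counted by a binomial coefficient.

\begin{lemma}\label{lem:filter}
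Let $G\ge k$ be an integer. A $k$-bounded wildcard index with space $S$ and query time $O(m+G+\occ)$ yields one with space $O(S+nG(eG/k)^k)$ and query time $O(m+\occ)$.
\end{lemma}
\begin{proof}
Patterns longer than $G$ are sent to the given index. For the others, we store a trie of all patterns of length at most $G$ that have at most $k$ wildcards and occur in $t$. Each node holds its list of occurrences, and children are found by perfect hashing~\cite{FKS}. A text position appears in at most $G\sum_{i\le k}\binom Gi\le G(eG/k)^k$ lists, and no list is empty.
\end{proof}

If $k\ge\sqrt{\log n}$, we apply the lemma to Theorem~\ref{thm:wild} with $r=\lfloor\sqrt{\log n}\rfloor$ and $G=2^rk\lceil\log n\rceil$. Both terms of the space are then $2^{O(k\sqrt{\log n})}$. If $\log\log n\le k<\sqrt{\log n}$, we apply it to the wildcard index of Cole et~al.~\cite{CGL}, which has space $O(n\log^kn)$ and query time $O(m+2^k\log\log n+\occ)$. With $G=2^kk$, both terms are $n2^{O(k^2)}$. This proves Theorem~\ref{thm:opt}.

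\section{A Matching Lower Bound}\label{sec:lower}
We prove Theorem~\ref{thm:lower} in the pointer machine model used in~\cite{AN,CFS,Chazelle90}. An index is a directed graph of out-degree at most two with a source, and each node may hold one text position. A query explores the graph from the source, and it must reach a node holding each position that it reports. The space is the number of nodes, and the query time is the number of nodes explored. All other information is free. The index of Theorem~\ref{thm:wild} has this form once its arrays are replaced by balanced trees.

\subsection{Small Pieces of a Search}
We need the following version of the argument of Chazelle~\cite{Chazelle90} and Afshani~\cite{Afshani}.

\begin{lemma}\label{lem:pm}
Consider an index with $S$ nodes, and let $A,h\ge1$ with $h$ an integer. There is a family $\mathcal F$ of at most $S2^{O(Ah)}$ sets of $h$ text positions with the following property. If a query has $\occ\ge h$ occurrences and explores at most $A\cdot\occ$ nodes, then its occurrences include a member of $\mathcal F$.
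\end{lemma}
\begin{proof}
The explored nodes form a binary tree rooted at the source. Mark one node for each occurrence. Repeatedly cut off a lowest subtree that contains at least $h$ marked nodes. Each piece has fewer than $2h$ marked nodes, and fewer than $h$ remain at the end. So there are at least $\occ/(3h)$ pieces, and one of them has at most $3Ah$ nodes. A piece of this size, together with $h$ of its nodes, is specified by its root and $O(Ah)$ further bits. Let $\mathcal F$ contain all sets of $h$ positions that can be specified in this way.
\end{proof}

\subsection{The Hard Text}
We may assume that $n$, and hence $r$, is large. Set
\[
h=\lfloor k/r\rfloor,\qquad
V=\bigl\lfloor2^{\min(r/2,\,(\log n)/(4r))}\bigr\rfloor,\qquad
Z=\Bigl\lfloor\frac n{4(4V)^r}\Bigr\rfloor.
\]
The assumptions on $r$ give $h\ge32$, $V\ge4$ and $kV\le2^r$. Also $(4V)^r\le V^{2r}\le\sqrt n$, so $Z\ge n/(8V^{2r})$.

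Let $[N]=\{1,\ldots,N\}$. Each pair $(z,x)\in[Z]\times[hV]^r$ defines a \emph{record}. It consists of the symbol \$, a binary code for $z$ of length $\lceil\log Z\rceil$, then $r$ blocks of length $hV$, and finally $k-hr$ zeros. Block $i$ has a one at position $x_i$ and zeros elsewhere. The length of a record is at most $2+\log n+kV\le2^{r+1}$. We select each record independently with probability $(2/h)^r$ and concatenate the selected records.

A \emph{query} is given by $z\in[Z]$ and sets $Q_1,\ldots,Q_r\subseteq[hV]$ of size $h$. Its pattern has the layout of a record for $z$. Block $i$ has wildcards at the positions in $Q_i$ and zeros elsewhere, and the last $k-hr$ symbols are wildcards. The pattern has exactly $k$ wildcards. Its occurrences are the selected records $(z,x)$ with $x\in Q_1\times\cdots\times Q_r$.

A set of records is \emph{spread} if it uses more than $hr/8$ distinct pairs $(i,x_i)$. A query is \emph{good} if it has at least $2^{r-1}$ occurrences and every $h$ of them form a spread set.

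\begin{lemma}\label{lem:text}
For some selection, the text has length at most $n$ and at least half of the queries are good.
\end{lemma}
\begin{proof}
Fix a query. Its number of occurrences is binomial with mean $2^r$. By Chebyshev's inequality, it is below $2^{r-1}$ with probability at most $4/2^r\le1/16$.

If some $h$ occurrences are not spread, they lie in a box $Q'_1\times\cdots\times Q'_r$ with $Q'_i\subseteq Q_i$ and $\sum_i|Q'_i|\le hr/8$. There are at most $2^{hr}$ such boxes. By the inequality of arithmetic and geometric means, each has at most $(h/8)^r$ points. It therefore contains $h$ selected records with probability at most $((h/8)^r(2/h)^r)^h=4^{-hr}$. So the query fails to be good with probability at most $1/16+2^{-hr}\le1/8$.

By Markov's inequality, at least half of the queries are good with probability at least $3/4$. The expected number of selected records is $Z(2V)^r$, so with probability at least $1/2$ there are at most $2Z(2V)^r$ of them. In that case the text has length at most $4Z(4V)^r\le n$.
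\end{proof}

\subsection{Obtaining the Bound}
Take this text and pad it at the end with copies of \$ to length $n$. Padding creates no occurrences, since every pattern contains a zero. Consider an index for it with $S$ nodes and query time $O(m+2^r+\occ)$. A good query has $m\le2^{r+1}$ and $\occ\ge2^{r-1}\ge h$, so it explores $O(\occ)$ nodes. By Lemma~\ref{lem:pm}, its occurrences include a member of a fixed family $\mathcal F$ of size $S2^{O(h)}$. That member is spread.

A random $h$-element subset of $[hV]$ contains $a$ given elements with probability at most $V^{-a}$. Hence a fixed spread set lies among the occurrences of at most a fraction $Z^{-1}V^{-hr/8}$ of the queries. Since half of the queries are good, $|\mathcal F|\ge\frac12ZV^{hr/8}$. Using $h\ge32$, we obtain
\[
S\ \ge\ n\,V^{hr/8-2r}\,2^{-O(h)}\ \ge\ n\,V^{hr/16}\,2^{-O(h)}\ =\ n\cdot2^{\Omega(k\min(r,\,(\log n)/r))}.
\]
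For mismatches, replace each wildcard by a letter that does not occur in the text. These $k$ letters use up all $k$ mismatches, so the occurrences are unchanged. This completes the proof of Theorem~\ref{thm:lower}.

\section{Variable Length Gaps}\label{sec:gaps}
We reduce variable length gaps to edit distance. Write each gap $\gap{a}{b}$ as $a$ wildcards followed by $b-a$ \emph{optional wildcards}, each of which matches one character or none.

Let \$ and \# be new symbols. For a string $x$, let $\hat x=\$\,x[1]\,\$\,x[2]\cdots\$\,x[|x|]\,\$$. Form a string $p'$ from the pattern by replacing each character $c$ by $\$c$, each wildcard by $\$\#$ and each optional wildcard by $\#\#$, and then appending \$. The number of copies of \# in $p'$ is $K=A+2(B-A)\le2k$.

\begin{lemma}\label{lem:gaps}
A string $x$ matches $p$ if and only if $\ed(\hat x,p')\le K$.
\end{lemma}
\begin{proof}
The symbol \# does not occur in $\hat x$, so each copy of it costs one operation. Hence $\ed(\hat x,p')\le K$ if and only if $\hat x$ arises from $p'$ by deleting or substituting each \# and changing nothing else.

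Cut $p'$ before each \$. Apart from the final \$, this gives a possibly empty initial piece $(\#\#)^h$ and pieces of the forms $\$c(\#\#)^h$ and $\$\#(\#\#)^h$. In $\hat x$ the symbol \$ occupies exactly the odd positions, so each piece must turn into a string of even length. The initial piece can thus stand for any string of $0$ to $h$ characters of $x$. The piece $\$c(\#\#)^h$ can stand for $c$ followed by $0$ to $h$ characters, and $\$\#(\#\#)^h$ for any $1$ to $h+1$ characters. These are exactly the strings matched by the corresponding parts of $p$.
\end{proof}

For each $1\le K\le2k$ we build the $K$-edit index of Section~\ref{sec:edit} for $\hat t$, with parameter $\min(r,K)$. Its root instance contains only the substrings $\hat t[2i-1,2j+1]$, which encode the substrings $t[i,j]$. Patterns with $K=0$ are answered by a suffix tree. A query forms $p'$ in time $O(m+k)$ and searches the index for its value of $K$. By Lemma~\ref{lem:gaps}, the answer is the set of matching substrings. The bounds of Theorem~\ref{thm:gaps} now follow from those of Theorem~\ref{thm:edit}.

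\section{Conclusion}
For edits, mismatches, wildcards and variable length gaps, single exponential space is enough to make the base of the exponential in the query time as close to one as desired. As a consequence, a logarithmic number of errors can be handled exactly, with polynomial preprocessing and an arbitrarily small polynomial search time. For wildcards we have determined how much space this takes on a pointer machine.

Three questions remain open. For edits and mismatches, our exponent has a factor $\log(2k/r)$ that may be avoidable, and for edits our reporting time is $2^r\occ$ rather than $\occ$. Our lower bound does not apply to general RAM data structures. Finally, we have not settled the question of Bille et~al.~\cite{BGVV} in full. For $k$ much larger than $\log n$, the known consequences of SETH do not exclude truly sublinear queries with space that is superpolynomial in $n$ but subexponential in $k$.

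\end{document}
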